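\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
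\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\loc}{loc}

\begin{document}
\title[Modular symbols and Selmer groups over abelian fields]{Modular symbols and the structure of Selmer groups of elliptic curves over abelian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula, in terms of modular symbols, for the $p^\infty$-Selmer groups of an elliptic curve over $\Q$ without complex multiplication. It goes beyond the structure theorems of Kurihara and C.-H. Kim in three ways.
\begin{itemize}
\item It holds for every prime $p$, including $2$, whatever the reduction type and the residual representation.
\item No form of the Iwasawa main conjecture is assumed, and the rank is arbitrary.
\item It holds over every abelian number field, even of degree divisible by $p$. It gives the exact group structure, and the Galois module structure of the sum of the Selmer group and its twist by inversion.
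\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
\subsubsection{}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$, and let $p$ be a prime. The conjecture of Birch and Swinnerton-Dyer predicts how large $\Sel(\Q,E[p^\infty])$ is, but not how it decomposes. Kurihara \cite{Kur} found that modular symbols also contain this finer information, and Kim \cite[Thms.~1.1 and 1.8]{Kim} proved the following. Suppose that
\begin{enumerate}
\item[(a)] $p\geq5$ and $E$ is semi-stable at $p$,
\item[(b)] the Galois representation on $E[p]$ is surjective, and
\item[(c)] the main conjecture holds after inverting $p$, or the analytic rank is at most one.
\end{enumerate}
Then $\Sel(\Q,E[p^\infty])$ is determined by the Kurihara numbers $\sum_a[a/n]^+\prod_{\ell\mid n}\log_\ell a$.

\subsubsection{}
We prove a structure theorem which needs none of (a), (b), (c), and in which $\Q$ is replaced by any abelian field. It uses power series deformations of the Kurihara numbers, which we call \emph{Kurihara series}. For a module $B$ over the group ring of an abelian group, let $B^\iota$ be its twist by the involution $\iota:g\mapsto g^{-1}$.

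\begin{thm}[Theorem \ref{thm:structure}]\label{thm:main}
Let $E/\Q$ be an elliptic curve without complex multiplication, $p$ any prime, and $F$ any finite abelian extension of $\Q$, with Galois group $G$. Then the $\Z_p[G]$-module
\[
\Sel(F,E[p^\infty])\oplus\Sel(F,E[p^\infty])^\iota
\]
is determined by the Kurihara series of $E$ through formula \eqref{eq:main}. In particular, these series determine
\begin{enumerate}
\item $\Sel(F,E[p^\infty])$ as a $\Z_p$-module, and
\item $\Sel(F,E[p^\infty])$ as a $\Z_p[G]$-module, if $p\nmid\#G$ or $G$ has exponent two.
\end{enumerate}
\end{thm}

If the $p$-part of the Tate--Shafarevich group of $E/F$ is finite, then (1) gives its structure and the rank of $E(F)$.

\subsubsection{}
Three obstacles have to be overcome.
\begin{enumerate}
\item Under (a) and (b), the Kurihara numbers all vanish unless the main conjecture holds at the augmentation ideal \cite[Thm.~1.4]{Kim}. We use only \emph{ratios} of Kurihara series. A failure of the main conjecture contributes a common factor, which cancels.
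\item The method of Kolyvagin systems detects Selmer classes by localizing them. For $p=2$ there are non-zero Selmer classes which are locally trivial everywhere, already with coefficients in $E[4]$ \cite{Cre}. We work over a tame tower with at least three variables. There the undetected classes live in codimension at least three, and the functor $\Ext^1$ restores them.
\item Fitting ideals do not classify modules over $\Z_p[G]$. We construct a module with a pairing directly from the Kurihara series.
\end{enumerate}
The argument runs as follows.
\[
\xymatrix@R=1.7em@C=5em{
\txt{Kato's Euler system}\ar@{=>}[r]^-{\text{Thm.~\ref{thm:minors}}}&
\txt{ratios of Kurihara series are the\\ principal minors of one matrix}\ar@{=>}[d]^-{\text{Prop.~\ref{prop:generation}}}\\
\txt{the Selmer group over $F$}&
\txt{the Selmer module of the tower,\\ up to codimension three}\ar@{=>}[l]_-{\text{Thm.~\ref{thm:structure}}}
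}
\]

\subsubsection{}
The theorem has limits. We prove no new case of the main conjecture, and hence none of the non-triviality of Kato's Kolyvagin system, which is the other conclusion of \cite[Thm.~1.1]{Kim}. Our formula uses more modular symbols than Kim's and is less elementary. We do not separate the two summands in general, because principal minors do not distinguish a matrix from its transpose. Curves with complex multiplication are not treated, since their Galois images contain no non-trivial unipotent element.

\subsection{Limit primes and Kurihara series}
\subsubsection{}
From now on $E,p,F,G$ are as in Theorem \ref{thm:main}. Let $T$ be the $p$-adic Tate module, $V=T\otimes\Q_p$, and $\rho$ the representation of $G_\Q$ on $T$. Fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$. Choose a prime $c\equiv1\pmod{6Np\disc F}$, and let $S$ consist of $\infty$ and the primes dividing $cNp\disc F$. Put
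\[
\cF_j=F\big(\mu_{p^{j+1}},\ v^{1/p^j}:v\in S,\ v\ne\infty\big),\qquad \cF=\textstyle\bigcup_j\cF_j .
\]
Fix a non-principal ultrafilter on the integers $j\geq1$. The expressions ``almost all $j$'' and $\lim_j$ refer to it. Its role is to select convergent subsequences.

A \textbf{limit prime} is a sequence $\ell=(\ell_j)$ of primes outside $S$ such that $\ell_j$ splits completely in $\cF_j$. Sequences which agree for almost all $j$ are identified. Fix a discrete logarithm $\log_{\ell_j}$ modulo each $\ell_j$. Modulo $p^j$ it is a character of $G_\Q$, and it vanishes on the decomposition groups at all $v\in S$. Put $a_\ell=\lim_ja_{\ell_j}(E)\in\Z_p$, and call $\ell$ \textbf{regular} if $a_\ell\neq2$.

\subsubsection{}
Let $\fq$ be a finite set of at least three regular limit primes. Put
\[
\Lambda=\Z_p[[Y_q:q\in\fq]],\quad I=(Y_q:q\in\fq),\quad K=\operatorname{Frac}\Lambda,\quad R=\Lambda[G],\quad \gamma_q=1+Y_q .
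\]
Extend $\iota$ to $R$ by $\gamma_q\mapsto\gamma_q^{-1}$. A limit prime $\ell$ is a \textbf{Kolyvagin prime} if
\begin{itemize}
\item $a_\ell=2$, and $\lim_j\log_{q_j}\ell_j=0$ for every $q\in\fq$, and
\item the largest power $d$ of $p$ with $E[d]\subseteq E(\mathbb F_{\ell_j})$ has the same value $d_\ell$ for almost all $j$.
\end{itemize}

\subsubsection{}
Let $f_E$ be the newform of $E$, and $\Omega^\pm$ its real and imaginary periods. The modular symbols are defined by $2\pi\int_0^\infty f_E(r+iy)\,dy=[r]^+\Omega^++[r]^-\Omega^-$. They are rational with bounded denominators, by the Manin--Drinfeld theorem. Let $\xi$ be a primitive Dirichlet character unramified outside $S$, of conductor $f_\xi$ and sign $\pm$. For a finite set $\fn$ of Kolyvagin primes, put $d_\fn=\prod_{\ell\in\fn}d_\ell$ and $m_j=f_\xi\prod_{\ell\in\fq\cup\fn}\ell_j$. The \textbf{Kurihara series} is
\[
\delta_{\fn,\xi}=\frac1{d_\fn}\lim_j\sum_{a\in(\Z/m_j)^\times}\xi(a)\Big[\frac a{m_j}\Big]^\pm\prod_{q\in\fq}\gamma_q^{\log_{q_j}a}\prod_{\ell\in\fn}\log_{\ell_j}a\ \in\ \Lambda\otimes\overline\Q_p .
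\]

\subsection{Ratios of Kurihara series}
\subsubsection{}
For a character $\chi$ of $G$ we want to form $\delta_{\fn,\chi}/\delta_{\emptyset,\chi}$. Without the main conjecture this could be $0/0$, so we first interpolate in the cyclotomic direction.

Let $L/\Q_p$ be a finite extension containing the roots of unity of order $\#G\cdot|\disc F|$, and let $\cO$ be its ring of integers. Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $\Q$, and write $\cO[[\Gamma]]=\cO[[X]]$. Put $H=\rH^1_{\mathrm{Iw}}(\Q_p,T\otimes\cO(\chi^{-1}))[1/p]$. For a character $\eta$ of $\Gamma$ of finite order and $\xi=\chi\eta$, let $\exp^*_\xi:H\to\overline\Q_p$ be the $\xi$-part $\sum_\sigma\bar\xi(\sigma)\sigma\exp^*$ of the dual exponential map, taken relative to a N\'eron differential. Let $H_0$ be the common kernel of these maps. With $\tau(\xi)$ the Gauss sum, define the non-zero numbers
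\[
\varepsilon_\xi=\frac{(c^2-c\,\xi(c))^2}{\tau(\xi)}\prod_{v\mid Np}\Big(1-\frac{a_v\bar\xi(v)}v+\mathbf 1_{v\nmid N}\frac{\bar\xi(v)^2}v\Big).
\]

\begin{prop}\label{prop:interpolation}
\begin{enumerate}
\item There is an $\cO[[X]]$-linear map $\phi:H/H_0\to\cO[[X]][1/p]$ whose reduction modulo $X$ is $\exp^*_\chi$.
\item There is a unique $\mathbf d_\fn\in(H/H_0)[[Y_q:q\in\fq]]$ with $\exp^*_{\chi\eta}(\mathbf d_\fn)=\varepsilon_{\chi\eta}\,\delta_{\fn,\chi\eta}$ for all $\eta$.
\end{enumerate}
\end{prop}
\begin{proof}
See \S\ref{sec:local} and \S\ref{sec:reciprocity}.
\end{proof}

Thus $\phi(\mathbf d_\fn)$ is a $p$-adic $L$-function built from modular symbols and from data local at $p$. Define
\[
D_{\fn,\chi}=\frac{\phi(\mathbf d_\fn)}{\phi(\mathbf d_\emptyset)}\bigg|_{X=0}.
\]
If $\delta_{\emptyset,\chi}\ne0$, this is simply $\delta_{\fn,\chi}/\delta_{\emptyset,\chi}$.

\subsubsection{}
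We say that the \emph{main conjecture holds at $\chi$} if, for the global Iwasawa cohomology of $V\otimes\chi^{-1}$ localized at $(X)$, the module $\rH^2$ and the quotient of $\rH^1$ by Kato's zeta element have the same finite length \cite[Conj.~12.10]{Kato}.

\begin{thm}\label{thm:minors}
There is a finite set $\fq_0$ of at least three regular limit primes such that the following hold for every $\fq\supseteq\fq_0$.
\begin{enumerate}
\item Each $D_{\fn,\chi}$ is well defined and independent of $\phi$. There is a matrix $(M_{\ell\ell'})$ over $K[G]$, indexed by the Kolyvagin primes, such that $D_{\fn,\chi}$ is the $\chi$-component of
\[
D_\fn=\det(M_{\ell\ell'})_{\ell,\ell'\in\fn}\in K[G].
\]
\item If the main conjecture holds at $\chi$, then $\delta_{\emptyset,\chi}\neq0$, so no interpolation is needed.
\end{enumerate}
If $L(E/F,1)\neq0$, any three regular limit primes can serve as $\fq_0$.
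\end{thm}
\begin{proof}
See \S\ref{sec:minors} and \S\ref{sec:imc}.
\end{proof}

\subsection{The Kurihara module and the structure of Selmer groups}
Let $\fq\supseteq\fq_0$. Call a Kolyvagin prime $o$ a \textbf{base prime} if $D_{o\ell}-D_oD_\ell\in R$ for all Kolyvagin primes $\ell\neq o$. Given $o$, let $\cP$ be the set of the other Kolyvagin primes. For distinct $\ell,\ell'\in\cP$ put
\[
C(\ell,\ell')=D_{o\ell\ell'}-D_oD_{\ell\ell'}-D_\ell D_{o\ell'}-D_{\ell'}D_{o\ell}+2D_oD_\ell D_{\ell'}\ \in\ K[G]/R .
\]
The \textbf{Kurihara module} $\cM$ is the $R$-span of the rows $C(\ell,\cdot)$ in the module of functions $\cP\to K[G]/R$ modulo functions of finite support. For an $R$-module $B$ write $B^*=\Hom_R(B,K[G]/R)$, and let $B^\vee$ be the Pontryagin dual, with $(rf)(b)=f(rb)$.

\begin{thm}\label{thm:structure}
Base primes exist. For every base prime, $\cM$ is a finitely generated torsion $\Lambda$-module, and $C$ extends uniquely to a symmetric $R$-bilinear pairing on $\cM$. For the induced map $\cM^{**}\to\cM^*$, there is an isomorphism of $\Z_p[G]$-modules
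\begin{equation}\label{eq:main}
\Sel(F,E[p^\infty])^\vee\oplus\Sel(F,E[p^\infty])^{\vee,\iota}\ \simeq\ \im\big(\cM^{**}\longrightarrow\cM^*/I\cM^*\big).
\end{equation}
If $a_q\not\equiv2\pmod p$ for all $q\in\fq$, the right side is all of $\cM^*/I\cM^*$.
\end{thm}
\begin{proof}
See \S\ref{sec:structure}.
\end{proof}

At most three Kolyvagin primes occur at a time, however large the Selmer group is. Isogenous curves have proportional modular symbols; the formula tells them apart through the integers $d_\ell$.

\subsection{Comparison with related results}
\subsubsection{Structure theorems}
Kim \cite{KimP} extended his theorem to newforms and to $p\geq3$, assuming large image and the localized main conjecture. Angurel \cite{Ang1} treated abelian fields of degree prime to $p$. For abelian fields of arbitrary degree, and under a large image hypothesis, Bullach and Honnor \cite{BH} showed that Mazur--Tate elements lie in the initial Fitting ideal of the dual Selmer group. The non-vanishing and the divisibility of Kato's Kolyvagin system are related to the main conjecture in \cite{BCGS,CS,SK}.

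\subsubsection{Methods}
Cohomology with limit primes comes from work of Sweeting \cite{Swe}; see also \cite{Ang2}. The series $\delta_{\emptyset,\xi}$ are close to the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}. Proposition \ref{prop:kolyvagin} is a version of Kolyvagin's relations \cite[Ch.~4]{Rub}, and Theorem \ref{thm:minors}(1) is modelled on the theory of core rank one of Mazur and Rubin \cite{MR}. Skew-Hermitian matrices were used to present Selmer modules in \cite{MRo,Kur}. The commutator argument of \S\ref{sec:heights} is of the kind used by Xu \cite{Xu}, who credits it to OpenAI and to Fan and Wan. The relation between principal minors and cyclic products is classical \cite{HL}.

\section{Patched Selmer complexes}
\subsection{Cochains}
\subsubsection{}
Let $\cG=\prod_jG_\Q$. For $g=(g_j)\in\cG$ put
\[
\rho(g)=\lim_j\rho(g_j),\qquad\log_\ell g=\lim_j\log_{\ell_j}g_j,\qquad\Psi(g)=\big(\lim_jg_j|_F\big)\prod_{q\in\fq}\gamma_q^{\log_qg}.
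\]
Then $\cG$ acts on $\TT=T\otimes R$ by $\rho\otimes\Psi^{-1}$. For a $\Lambda$-module $B$ write $\TT_B=\TT\otimes_\Lambda B$.

Let $\Sigma\supseteq\fq$ be a finite set of limit primes. Let $G_{\Sigma,j}$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\ell_j:\ell\in\Sigma\}$, and write $G_S$ when $\Sigma$ is empty. If $B$ is finite and $j$ is large, the same formula with $\log_{q_j}$ makes $\TT_B$ a $G_{\Sigma,j}$-module. Let $\bC_\Sigma(B)$ be the ultraproduct of the complexes of continuous cochains. For finitely generated $B$ take the inverse limit over the finite quotients of $B$. In general take the direct limit over finitely generated submodules. Denote the cohomology by $\bH^i_\Sigma(B)$.

By the Artin--Rees lemma, $\bC_\Sigma$ is an exact functor. So $\bC_\Sigma(\Lambda)$ is a complex of flat modules, and $\bC_\Sigma(B)=\bC_\Sigma(\Lambda)\otimes B$. For finite $B$ the groups $\rH^i(G_{\Sigma,j},\TT_B)$ have order bounded in $j$, since the number of ramified primes is bounded. Hence cohomology commutes with the inverse limits above, and $\bH^i_\Sigma(B)$ is finitely generated when $B$ is. Exact sequences, cup products and the reciprocity law therefore pass to the limit. A $1$-cochain defines a function $\cG\to\TT_B$ and is determined by it. Local cochains are defined in the same way. These constructions, and \S\ref{sec:cheb}, apply equally to the larger power series rings of \S\ref{sec:euler}.

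\subsubsection{}
For a limit prime $\ell$, choose in a decomposition group at each $\ell_j$ a Frobenius element with $\log_{\ell_j}=0$ and an inertia element with $\log_{\ell_j}=1$. They form elements $\varphi_\ell,\sigma_\ell\in\cG$. A local cocycle $x$ at $\ell$ is determined by its values on these two elements. As $\ell_j\to1$ in $\Z_p$, the tame relation gives
\begin{equation}\label{eq:tame}
(\varphi_\ell-1)x(\sigma_\ell)=(\sigma_\ell-1)x(\varphi_\ell).
\end{equation}
In particular, the local $\bH^0$ and $\bH^1$ at $q\in\fq$ are killed by $Y_q$ and by $\det_R(\varphi_q-1\mid\TT)$. These are coprime elements of $\Lambda$, because the second has constant term $2-a_q\ne0$.

For $\ell\notin\Sigma$ we have the localization sequence
\begin{equation}\label{eq:gysin}
\begin{split}
0\to\bH^1_\Sigma(B)\to\bH^1_{\Sigma\cup\ell}(B)&\xrightarrow{x\mapsto x(\sigma_\ell)}\TT_B^{\varphi_\ell=1}\\
&\xrightarrow{\ \partial\ }\bH^2_\Sigma(B)\to\bH^2_{\Sigma\cup\ell}(B)\to\TT_B/(\varphi_\ell-1).
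\end{split}
\end{equation}
If $IB=0$, it is not necessary here that $\Sigma\supseteq\fq$, and $\bH^i_\emptyset$ is the usual cohomology of $G_S$.

\subsection{Choosing primes}\label{sec:cheb}
Let $g\in\cG$ be such that all $g_j$ fix $\cF$. By Hermite's theorem, $G_{\Sigma,j}$ has only finitely many quotients of order at most $j$. By Chebotarev's theorem, there are infinitely many limit primes $\ell\notin\Sigma$ for which the $j$-th component of $\varphi_\ell$ can be chosen to agree with $g_j$ in all of them. We say that $\ell$ \textbf{represents} $g$. Then $\rho$, $\Psi$ and every cocycle in $\bC^1_\Sigma(B)$ take the same value on $\varphi_\ell$ as on $g$. We always let $\Sigma$ contain the primes already in use.

Let $\cG_0$ be the group of $g$ such that all $g_j$ fix $\cF$ and $\Psi(g)=1$. By Serre's theorem \cite{Ser}, $\rho(G_\Q)$ is open in $\mathrm{GL}_2(\Z_p)$. The extension $\cF/\Q$ is metabelian, and $\Psi$ can be adjusted by inertia at $\fq$. So $\rho(\cG_0)$ is open in $\mathrm{SL}_2(\Z_p)$. For a surjection $\lambda:T\to\Z_p$ put
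\[
\cG_\lambda=\{g\in\cG_0:\rho(g)\neq1,\ \lambda\circ\rho(g)=\lambda\}.
\]
This set is non-empty, and its elements are represented by Kolyvagin primes.

\begin{lem}\label{lem:visible}
Let $\lambda_1,\lambda_2$ be a basis of $\Hom(T,\Z_p)$, and let $x\in\bC^1_\Sigma(B)$ be a cocycle. If $\lambda_i(x(g))=0$ for $i=1,2$ and all $g\in\cG_{\lambda_i}$, then $I$ kills the class of $x$.
\end{lem}
\begin{proof}
Let $h\in\cG_0\cap\ker\rho$ and $g\in\cG_{\lambda_i}$. Then $hg\in\cG_{\lambda_i}$ and $x(hg)=x(h)+x(g)$. Hence $x(h)=0$. For $q\in\fq$ and any $g\in\cG$, the commutator of $\sigma_q$ and $g$ lies in $\cG_0\cap\ker\rho$. So $x(\sigma_qg)=x(g\sigma_q)$, which says that $(\gamma_q^{-1}-1)x(g)=(g-1)x(\sigma_q)$.
\end{proof}

\subsection{Selmer complexes and duality}
\subsubsection{}
Let $v\in S$. The characters $\log_q$ vanish at $v$, so locally $\TT_B=T[G]\otimes_{\Z_p}B$ with trivial action on $B$. Let $C_v$ be the cochain complex of $T[G]$ over $\Q_v$, and let $U_v=[C_v^0\to Z_v]$. Here $Z_v$ is the module of $1$-cocycles whose class lies in the Kummer image of $E(F\otimes\Q_v)\widehat\otimes\Z_p$; for $v\ne p$ these are all the $1$-cocycles. The complexes $U_v$ and $C_v/U_v$ are $\Z_p$-torsion-free.

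At each level $j$, take the cone, shifted by $-1$, of the map from global cochains to $\bigoplus_{v\in S}(C_v/U_v)\otimes B$. In the limit this gives a flat complex $\cC$, which imposes no condition at $\fq$. Adding the full local complexes at the primes of $\fq$ to the target gives a complex $\cC_c$ and a map $\cC_c\to\cC$. Put
\[
\bS(B)=\rH^1(\cC\otimes B),\quad\bS_c(B)=\rH^1(\cC_c\otimes B),\quad\cX=\bS(\Lambda^\vee)^\vee,\quad\cY=\bS_c(\Lambda^\vee)^\vee .
\]
These are $R$-modules, $\bS(B)\subseteq\bH^1_\fq(B)$, and there is a natural map $\cX\to\cY$.

For finite $B$, Tate's local duality for $E$ shows that $U_v\otimes B$ and $U_v\otimes B^\vee$ are orthogonal complements under the Weil pairing. At $\infty$ one uses Tate cochains, which leaves $C_v/U_v$ unchanged. Poitou--Tate duality for Selmer complexes \cite[Chs.~5 and 6]{Nek} then gives perfect pairings
\[
\rH^i(\cC\otimes B)\times\rH^{3-i}(\cC_c\otimes B^{\vee,\iota})\to\Q_p/\Z_p,
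\]
for which $r\in R$ is adjoint to $r^\iota$. Hence both complexes have cohomology only in degrees $0$ to $3$, and
\begin{equation}\label{eq:PT}
\rH^2(\cC)\simeq\cY^\iota,\qquad\rH^2(\cC_c)\simeq\cX^\iota .
\end{equation}
The sequence \eqref{eq:gysin} also holds for $\cC$, and there $\partial$ is dual to localization at $\ell$, up to a universal sign.

\subsubsection{}
We identify $\Hom_\Lambda(-,B)$ with $\Hom_R(-,B[G])$. In particular $(-)^*=\Ext^1_\Lambda(-,\Lambda)$ on finitely generated torsion modules. We often use that $\Ext^i_\Lambda(B,\Lambda)=0$ when $i$ is smaller than the codimension of the support of $B$.

\begin{lem}\label{lem:represent}
There are natural maps $\bS_c(B)\to\Hom_\Lambda(\cY,B)$ and $\bS(B)\to\Hom_\Lambda(\cX,B)$. The first is always bijective. The second is bijective for $B=K$ and for $B=K/\Lambda$.
\end{lem}
\begin{proof}
Since $\Lambda$ is regular, $\cC$ is perfect. Thus $\cC\otimes B=\mathrm R\Hom(P,B)$, where $P$ is the dual complex and $\rH^{-i}(P)=\rH^i(\cC\otimes\Lambda^\vee)^\vee$. This gives an exact sequence
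\[
0\to\Ext^1(\rH^0(P),B)\to\bS(B)\to\Hom(\cX,B)\to\Ext^2(\rH^0(P),B).
\]
A vector fixed by all $\sigma_q$ is killed by $I$, so $\rH^0(P)=E(F)[p^\infty]^\vee$. This module is finite and $\dim\Lambda\geq4$. Hence the outer terms vanish for $B=K$ and $B=K/\Lambda$. For $\cC_c$ the corresponding $\rH^0$ is zero.
\end{proof}

The next control theorem is exact, even in the presence of rational torsion and Tamagawa factors.

\begin{prop}\label{prop:control}
The image of $\cX\to\cY/I\cY$ is isomorphic to $\Sel(F,E[p^\infty])^\vee$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:represent}, the map is dual to the composite
\[
\bS_c(\Q_p/\Z_p)\to\bS(\Q_p/\Z_p)\to\bS(\Lambda^\vee),
\]
where $\Q_p/\Z_p=\Lambda^\vee[I]$. The image of the first arrow consists of the classes which are locally trivial at $\fq$. Since $q$ is regular, $\varphi_q-1$ is surjective on $E[p^\infty][G]$. So a class is trivial at $q$ if and only if it is unramified there. By \eqref{eq:gysin} and Shapiro's lemma, the image is $\Sel(F,E[p^\infty])$.

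Suppose that a cocycle $x$ in this image becomes the coboundary of some $w\in\TT_{\Lambda^\vee}$. As $x(\sigma_q)=0$ for all $q$, we have $Iw=0$. So $x$ was already a coboundary.
\end{proof}

\section{Tame heights and the linking matrix}
\subsection{The set $\fq_0$}\label{sec:heights}
Put $V_\chi=V\otimes L(\chi^{-1})$. By \eqref{eq:gysin}, allowing ramification at regular primes does not change its cohomology. For $\mu\in L^\fq$, we say that a class \emph{lifts along $\mu$} if it lifts to the coefficients $L[t]/(t^2)$, where $Y_q=\mu_qt$.

\begin{prop}\label{prop:heights}
There is a set $\fq_0$ such that the following hold for all $\fq\supseteq\fq_0$.
\begin{enumerate}
\item $\bS(K)=0$.
\item For each $\chi$ there is a plane $\Pi\subseteq L^\fq$ such that, for every non-zero $\mu\in\Pi\otimes\overline L$, the classes of $\rH^1(G_S,V_\chi)\otimes\overline L$ which lift along $\mu$ form a space of dimension at most one.
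\end{enumerate}
\end{prop}
\begin{proof}
Fix $\chi$. We consider two pairs $\cH\subseteq\rH^1(G_S,V_\chi)$, $\cH'\subseteq\rH^1(G_S,V_{\bar\chi})$.
\begin{enumerate}
\item[(A)] Both are the Bloch--Kato Selmer groups.
\item[(B)] $\cH$ is the whole group, and $\cH'$ consists of the classes which are locally trivial at $S$.
\end{enumerate}
Global duality and the Euler characteristic formula give $\dim\cH=\dim\cH'$ in case (A), and $\dim\cH=\dim\cH'+1$ in case (B).

Choose cocycles representing $\cH$ and $\cH'$ linearly. For $x\in\cH$ and $y\in\cH'$, the class of $x\cup y$ in $\rH^2(G_S,L(1))$ is locally trivial, hence trivial. Write $x\cup y=d\epsilon$, with $\epsilon$ bilinear in $(x,y)$. Let $e$ be the Weil pairing. For $g\in G_\cF$ with $\operatorname{tr}\rho(g)\ne2$ put
\[
h_g(x,y)=\epsilon(g)+e\big(x(g),\,g(g-1)^{-1}y(g)\big).
\]

\emph{Step 1: the obstruction to lifting.} Suppose that $x$ lifts along $\mu$, as a Selmer class in case (A). Put $\omega=\sum\mu_q\log_q$. The lift is $x+tx'$ with $dx'=\omega\cup x$, so $x'\cup y+\omega\cup\epsilon$ is a $2$-cocycle with values in $L(1)$. At $v\in S$ we have $\omega=0$, and $x'$ is a cocycle orthogonal to $y$. So the local invariant at $v$ is zero.

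At $q\in\fq$ we have $y=dy_q$ with $y_q=(\varphi_q-1)^{-1}y(\varphi_q)$. There the $2$-cocycle is cohomologous to $\omega\cup(\epsilon+x\cup y_q)$. The second factor is an unramified cocycle, whose value on $\varphi_q$ is $h_{\varphi_q}(x,y)$. The reciprocity law therefore gives
\begin{equation}\label{eq:obstruction}
\sum_{q\in\fq}u_q\,\mu_q\,h_{\varphi_q}(x,y)=0\qquad\text{for all }y\in\cH',
\end{equation}
where $u_q\in\Z_p^\times$ depends only on $q$.

\emph{Step 2: the span of the $h_g$.} Let $g_1,g_2$ fix $F(E[p^\infty])$. Their commutator fixes $\cF$, and $x$ and $y$ vanish on it. From $d\epsilon=x\cup y$ we get
\begin{equation}\label{eq:commutator}
h_{[g_1,g_2]g}(x,y)-h_g(x,y)=e(x(g_2),y(g_1))-e(x(g_1),y(g_2)).
\end{equation}
The group $\rho(G_F)$ contains a scalar different from $1$, so restriction to $F(E[p^\infty])$ is injective on $\cH$ and $\cH'$. Also $V_\chi$ is absolutely irreducible, and $V_\chi\not\simeq V_{\bar\chi}$ if $\chi^2\neq1$. In that case the evaluation maps at the elements $g_1$ span $\Hom(\cH,V_\chi)\oplus\Hom(\cH',V_{\bar\chi})$. So by \eqref{eq:commutator} the $h_g$ span all bilinear forms on $\cH\times\cH'$. If $\chi^2=1$, then $\cH'\subseteq\cH$ and the evaluation maps span $\Hom(\cH,V_\chi)$. So the span of the $h_g$ contains the restriction of every symmetric form on $\cH$.

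Choose $\fq_0$, with at least three elements, so that for all $\chi$ and both pairs the forms $h_{\varphi_q}$, $q\in\fq_0$, have the same span as all the $h_g$.

\emph{Step 3.} In case (A), choose $\mu$ so that the form in \eqref{eq:obstruction} is non-degenerate. Then no non-zero Selmer class lifts along $\mu$. By Nakayama's lemma the $\chi$-part of $\bS(L[[t]])$ is zero, where $Y_q=\mu_qt$. Semicontinuity for the perfect complex $\cC$ gives (1).

In case (B), take bases $x_0,\dots,x_d$ of $\cH$ and $y_0,\dots,y_{d-1}$ of $\cH'$, with $y_k=x_k$ if $\chi^2=1$. The forms $(x_i,y_k)\mapsto\mathbf 1_{i+k=d-1}$ and $(x_i,y_k)\mapsto\mathbf 1_{i+k=d}$ lie in the span. Every non-trivial combination of them has rank $d$. Together with \eqref{eq:obstruction}, this gives (2).
\end{proof}

\subsection{The linking matrix}
\subsubsection{}
From now on we assume $\bS(K)=0$. The local cohomology at $\fq$ is torsion, so $\bS_c(K)=0$ too. Hence $\cX$ and $\cY$ are torsion. By \eqref{eq:PT} and Lemma \ref{lem:represent},
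\begin{equation}\label{eq:duals}
\cY^\iota\simeq\rH^2(\cC)\simeq\bS(K/\Lambda)\simeq\cX^*,\qquad\cX^\iota\simeq\rH^2(\cC_c)\simeq\bS_c(K/\Lambda)\simeq\cY^* .
\end{equation}

\begin{lem}\label{lem:reflexive}
The map $\cX\to\cX^{**}$ is bijective, and $\cX\to\cY$ is injective.
\end{lem}
\begin{proof}
Let $f\ne0$ in $\Lambda$ kill $\cY$. On $\Lambda/f$-modules we have $(-)^*=\Hom(-,\Lambda/f)$, and over the Gorenstein ring $\Lambda/f$ the dual of a finitely generated module is reflexive. By \eqref{eq:duals}, $\cX$ is therefore reflexive, and it has no non-zero pseudo-null submodule. The kernel of $\cX\to\cY$ is dual to a submodule of the sum of the local $\bH^1$ at $\fq$. It is pseudo-null by the remark following \eqref{eq:tame}, hence zero.
\end{proof}

\subsubsection{}
For a Kolyvagin prime $\ell$ write $\rho(\varphi_\ell)=1+d_\ell\,v_\ell\otimes\lambda_\ell$. Here $v_\ell\in T$ and $\lambda_\ell\in\Hom(T,\Z_p)$ are primitive, and $\lambda_\ell(v_\ell)=0$. For a cocycle $x$ with values in $\TT_B$ put
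\[
\alpha_\ell(x)=\lambda_\ell(x(\varphi_\ell))\in B[G].
\]
This depends only on the class of $x$. Taking $B=\Lambda^\vee$, we regard $\alpha_\ell$ as an element of $\cX$. By naturality, the map $\cX\to B[G]$ attached to $x\in\bS(B)$ sends $\alpha_\ell$ to $\alpha_\ell(x)$.

By \eqref{eq:gysin} for $\cC$, there is a unique class $x_\ell\in\bH^1_{\fq\cup\ell}(K)$ which satisfies the Selmer conditions at $S$ and has $x_\ell(\sigma_\ell)=v_\ell$. The \textbf{linking matrix} is
\[
M_{\ell\ell'}=\alpha_\ell(x_{\ell'})\in K[G].
\]
Other choices at $\ell$ multiply $\alpha_\ell$ by a unit of $R$ and $x_\ell$ by its inverse. This does not change the principal minors, nor the elements $m_\ell$ of \S\ref{sec:structure}. So we may adapt these choices whenever $\ell$ represents a given element.

\begin{prop}\label{prop:pairing}
There are units $\epsilon_\ell\in\Z_p^\times$ such that, for $\ell\neq\ell'$,
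\begin{equation}\label{eq:skew}
\epsilon_\ell M_{\ell\ell'}=-\epsilon_{\ell'}M_{\ell'\ell}^\iota .
\end{equation}
The pairing $\langle\ ,\ \rangle:\cX\times\cX^\iota\to K[G]/R$ defined by $\cX^\iota\to\cY^\iota\simeq\cX^*$ is skew-Hermitian. With a suitable choice of sign, $\langle\alpha_\ell,\epsilon_{\ell'}\alpha_{\ell'}\rangle=M_{\ell\ell'}\bmod R$ for $\ell\neq\ell'$.
\end{prop}
\begin{proof}
The Weil pairing with $v_\ell$ is a unit multiple of $\lambda_\ell$. So the local pairing at $\ell$ of an unramified class $x$ with a class taking the value $v_\ell$ on $\sigma_\ell$ is $\epsilon_\ell\alpha_\ell(x)$, for a unit $\epsilon_\ell$. Apply the reciprocity law to $x_{\ell'}\cup x_\ell$. The places in $S$ and $\fq$ contribute nothing, and the local pairings are Hermitian. This gives \eqref{eq:skew}.

Modulo $\TT$, the class $x_{\ell'}$ is unramified at $\ell'$, so it defines an element of $\bS(K/\Lambda)$. Its image in $\rH^2(\cC)$ is $\pm\partial(v_{\ell'})$. Under \eqref{eq:PT} this is the image of $\pm\epsilon_{\ell'}\alpha_{\ell'}$ in $\cY^\iota$. The signs are universal, and the last formula follows.

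Every value $\alpha_\ell\in\cX$ is taken by infinitely many primes. So \eqref{eq:skew} shows that the pairing is skew-Hermitian on the span of the $\alpha_\ell$. That span contains $I\cX$ by Lemma \ref{lem:visible}, and $K[G]/R$ has no $I$-torsion. Hence the pairing is skew-Hermitian on $\cX$.
\end{proof}

\section{Kato's Euler system and principal minors: Proof of Theorem \ref{thm:minors}}\label{sec:euler}
Fix a character $\chi$ of $G$.

\subsection{The local functional}\label{sec:local}
We prove Proposition \ref{prop:interpolation}(1). The ring $\cO[[X]][1/p]$ is a principal ideal domain, and $H$ is finitely generated over it. It suffices to show that $H/H_0$ has no $X$-torsion. For then $\exp_\chi^*$ factors through the maximal free quotient of $H/H_0$, and so it lifts.

Let $V'=V$ if $E$ is potentially supersingular at $p$. Otherwise let $V'$ be the one-dimensional quotient of $V|_{G_{\Q_p}}$ on which inertia acts through a finite group. Coates and Greenberg \cite[\S4]{CG} prove that over a deeply ramified field, such as the cyclotomic tower of a completion of $F$, the Kummer image in $\rH^1(E[p^\infty])$ is the image of the $\rH^1$ of the divisible subgroup which is Cartier dual to the image of $T$ in $V'$. By local duality, $H_0$ is therefore the kernel of $H\to\rH^1_{\mathrm{Iw}}(\Q_p,V'\otimes\chi^{-1})$.

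The $X$-torsion of the target is $\rH^0(\Q_p,V'\otimes\chi^{-1})$. By the weights of Frobenius, this vanishes unless $V_\chi$ is locally the representation of a Tate curve, say with period $q_E$. In that case the $X$-torsion maps isomorphically onto the line in $\rH^1(\Q_p,L)$ spanned by the logarithm of the cyclotomic character. The obstruction to lifting this class to $\rH^1(\Q_p,V_\chi)$ is $\pm\log_pq_E$. It is non-zero, because $q_E$ is transcendental \cite{BDGP}. So the image of $H$ contains no $X$-torsion. \qed

\subsection{The explicit reciprocity law}\label{sec:reciprocity}
\subsubsection{}
We use Kato's zeta elements of level $f_\chi p^kn$ \cite[(8.1.3)]{Kato}, with both auxiliary integers equal to $c$. We attach them to an element of $\mathrm{SL}_2(\Z)$ whose modular symbol has non-zero part of sign $\chi(-1)$, which exists by \cite[Thm.~13.6]{Kato}. After multiplication by a fixed integer they give, for square-free $n$ prime to $S$, classes
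\[
z_n\in\rH^1\big(\Q,\,T\otimes\cO[[X]][(\Z/n)^\times]\big)
\]
which are unramified outside $S$ and $n$. The action is $\rho\otimes\Psi^{-1}$, where $\Psi$ is now the product of $\chi$ and the tautological characters. By \cite[Prop.~8.12, Thms.~6.6 and 9.7]{Kato}, they have the following properties.
\begin{enumerate}
\item[(K1)] The class $z_{n\ell}$ projects to $\big(1-a_\ell\ell^{-1}\Psi(\ell)^{-1}+\ell^{-1}\Psi(\ell)^{-2}\big)z_n$.
\item[(K2)] There is a constant $b\ne0$ such that, for $\xi=\chi\eta$ and every even character $\psi$ modulo $n$,
\[
\exp^*_{\xi\psi}(\loc_pz_n)=b\,(c^2-c\,\xi\psi(c))^2\,L_{(Npn)}(E,\overline{\xi\psi},1)/\Omega^\pm .
\]
\end{enumerate}
The subscript means that the Euler factors at the primes dividing $Npn$ are removed.

Let $\fn$ be a finite set of limit primes outside $\fq$, and put $n_j=\prod_{\ell\in\fq\cup\fn}\ell_j$. Project $(\Z/n_j)^\times$ to a product of copies of $\Z/p^j$ by the discrete logarithms. In the limit the $z_{n_j}$ give a class $z_\fn$ with coefficients in $\cO[[X,Y_\ell:\ell\in\fq\cup\fn]]$, where now $\Psi(\sigma_\ell)=1+Y_\ell$ for all these $\ell$. Property (K1) becomes
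\begin{equation}\label{eq:norm}
z_\fn|_{Y_\ell=0}=\det(\varphi_\ell-1)\,z_{\fn\smallsetminus\ell}.
\end{equation}

\subsubsection{}
We prove Proposition \ref{prop:interpolation}(2). Uniqueness holds by the definition of $H_0$. Fix $\xi=\chi\eta$, and let $n=n_j$ with $j$ so large that $\xi$ is trivial on the primes dividing $n$. In the group ring of $(\Z/n)^\times$ consider
\[
\theta_n=\sum_{a\in(\Z/f_\xi n)^\times}\xi(a)\Big[\frac a{f_\xi n}\Big]^\pm\langle a\rangle,\qquad\mathfrak g_n=\sum_{a\in(\Z/n)^\times}e^{2\pi ia/n}\langle a\rangle,
\]
and project both to the quotient above. The prime $p$ splits in the corresponding field, so $\mathfrak g_n$ then has coefficients in $\Z_p$. Its augmentation is $\pm1$, so it is a unit.

Let $\psi$ be a character of this quotient. It is even and trivial on the primes in $S$, so $\tau(\xi\psi)=\tau(\xi)\tau(\psi)$. With products over the primes $\ell\mid n$ at which $\psi$ is unramified, we have \cite[\S1]{MT}
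\begin{align*}
\psi(\theta_n)&=\tau(\xi\psi)\,\frac{L(E,\overline{\xi\psi},1)}{\Omega^\pm}\prod\big(a_\ell-\psi(\ell)-\bar\psi(\ell)\big),&
\psi(\mathfrak g_n)&=\tau(\psi)\prod(-\psi(\ell)).
\end{align*}
By (K2), the value at $\psi$ of $(b\varepsilon_\xi)^{-1}\mathfrak g_n\exp^*_\xi(\loc_pz_n)$ is given by the formula for $\psi(\theta_n)$, except that $(\ell^{-1}-1)(a_\ell-\bar\psi(\ell))$ is added to the factor at $\ell$. The norm element of $(\Z/\ell)^\times$ has value $\ell-1$ at $\psi$ if $\psi$ is unramified at $\ell$, and value $0$ otherwise. Expand the product. We see that the two elements differ by a sum of integral multiples of lifts of the $\theta_{n'}$, $n'\mid n$, each multiplied by at least one norm element. The denominators of the $\theta_{n'}$ are bounded, and the norm elements tend to $0$ with $j$. With $\mathfrak g=\lim_j\mathfrak g_{n_j}$ we obtain
\[
\mathfrak g\cdot\exp^*_\xi(\loc_pz_\fn)=b\,\varepsilon_\xi\lim_j\theta_{n_j}.
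\]
Put $Y_\fn=\prod_{\ell\in\fn}Y_\ell$. If $\fn$ consists of Kolyvagin primes, the coefficient of $Y_\fn$ in $\lim_j\theta_{n_j}$ is $d_\fn\delta_{\fn,\xi}$. So the coefficient of $Y_\fn$ in $(bd_\fn)^{-1}\mathfrak g\loc_pz_\fn$ is the required $\mathbf d_\fn$. \qed

\subsection{Kolyvagin's relations}
Let $A$ be the localization of $\cO[[X,Y_q:q\in\fq]]$ at $(X)$. It is a discrete valuation ring with residue field $K\otimes L$. Fix $q\in\fq$. Over $A$, the element $\sigma_q-1$ acts by an invertible scalar. So every class has a unique cocycle which vanishes on $\sigma_q$. We always use this cocycle, and then \eqref{eq:norm} is an identity of cocycles.

\begin{prop}\label{prop:kolyvagin}
Let $\fn$ be a set of $\nu$ Kolyvagin primes, and $J=(Y_\ell:\ell\in\fn)$. Then $z_\fn\equiv d_\fn Y_\fn\kappa_\fn\pmod{J^{\nu+1}}$ for a cocycle $\kappa_\fn$ with coefficients in $A$. For $\ell\in\fn$,
\[
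\kappa_\fn(\sigma_\ell)=\alpha_\ell(\kappa_{\fn\smallsetminus\ell})\,v_\ell,\qquad\alpha_\ell(\kappa_\fn)=0 .
\]
Moreover $\phi(\mathbf d_\fn)=(-1)^\nu u\,\phi(\loc_p\kappa_\fn)$, where $u\in A^\times$ does not depend on $\fn$.
\end{prop}
\begin{proof}
For $\ell\in\fn$ we have $\det(\varphi_\ell-1)=(1-\Psi(\varphi_\ell)^{-1})^2\in J^2$. By \eqref{eq:norm} and induction, $z_\fn|_{Y_\ell=0}$ has order at least $\nu+1$. Every monomial of degree at most $\nu$, other than $Y_\fn$, omits some variable. This gives the congruence. The last assertion follows, since modulo $J$ the unit $\mathfrak g$ is $(-1)^\nu$ times the one for $\fn=\emptyset$.

By \eqref{eq:norm}, $z_\fn(\sigma_\ell)$ is divisible by $Y_\ell$. Write $z_\fn(\sigma_\ell)=(\sigma_\ell-1)w$. Then $z_\fn(\varphi_\ell)=(\varphi_\ell-1)w$ by \eqref{eq:tame}. We claim that
\begin{equation}\label{eq:congruence}
w|_{Y_\ell=0}=\operatorname{adj}(\varphi_\ell-1)\,z_{\fn\smallsetminus\ell}(\varphi_\ell).
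\end{equation}
By \eqref{eq:norm}, this holds after applying $\varphi_\ell-1$, which is injective if $\Psi(\varphi_\ell)\neq1$. To reduce to this case, choose $g\in\cG$ which fixes $\cF$, has $\operatorname{tr}\rho(g)\neq2$, and moves each $\ell_j^{1/p}$; the last condition can be arranged by inertia at $\ell$. A prime $q'$ representing $g$ is regular, and $\log_{q'}\varphi_\ell\ne0$. So \eqref{eq:congruence} holds for $\fn\cup q'$. Now put $Y_{q'}=0$ and cancel the non-zero factor $\det(\varphi_{q'}-1)$. This proves the claim.

We have $w\equiv-d_\fn Y_{\fn\smallsetminus\ell}\,\kappa_\fn(\sigma_\ell)$ modulo $J^\nu$, and $\operatorname{adj}(\varphi_\ell-1)\equiv-d_\ell\,v_\ell\otimes\lambda_\ell$ modulo $J$. So \eqref{eq:congruence} gives the first relation. It follows that $\lambda_\ell(w)\in J^\nu$. Hence $\lambda_\ell(z_\fn(\varphi_\ell))=(\Psi(\varphi_\ell)^{-1}-1)\lambda_\ell(w)$ lies in $J^{\nu+1}$, which is the second relation.
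\end{proof}

\subsection{Proof of Theorem \ref{thm:minors}(1)}\label{sec:minors}
\subsubsection{}
Write $\phi$ also for $\phi\circ\loc_p$. The complex $\cC\otimes K$ has no cohomology in degrees $\leq2$. Hence $\bH^2_\fq(A/X)=0$, and $\exp^*_\chi$ maps $\bH^1_\fq(A/X)$ isomorphically onto $A/X$. By Nakayama's lemma, $\bH^2_\fq(A)=0$ and
\begin{equation}\label{eq:phi}
\phi:\bH^1_\fq(A)\xrightarrow{\ \sim\ }A .
\end{equation}
By \eqref{eq:gysin}, the $\chi$-part of $x_\ell$ has a unique lift $\tilde x_\ell\in\bH^1_{\fq\cup\ell}(A)$ with $\phi(\tilde x_\ell)=0$ and $\tilde x_\ell(\sigma_\ell)=v_\ell$. Put $\widetilde M_{\ell\ell'}=\alpha_\ell(\tilde x_{\ell'})\in A$.

By Rohrlich's theorem \cite{Roh}, $L(E,\overline{\chi\eta},1)\neq0$ for some $\eta$. Then $\delta_{\emptyset,\chi\eta}$ has non-zero constant term, so $\kappa_\emptyset\ne0$. By \eqref{eq:phi}, $\phi(\kappa_\emptyset)\ne0$. In view of Proposition \ref{prop:kolyvagin}, it now suffices to prove
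\begin{equation}\label{eq:minor}
\phi(\kappa_\fn)=\phi(\kappa_\emptyset)\cdot\det(-\widetilde M_{\ell\ell'})_{\ell,\ell'\in\fn}.
\end{equation}

\subsubsection{}
We first add one prime to $\fn$. By Lemma \ref{lem:visible}, there are $\lambda$ and $g\in\cG_\lambda$ such that $\lambda(\kappa_\emptyset(g))\neq0$ and $\lambda(v_\ell)\ne0$ for all $\ell\in\fn$. Replacing $g$ by $\sigma_\ell g$ adds $\lambda(v_\ell)$ to $\lambda(x_\ell(g))$, and does not affect the other classes. So we can find a Kolyvagin prime $\ell^*$ such that $\alpha_{\ell^*}(\kappa_\emptyset)\neq0$ and $M_{\ell^*\ell}\in K[G]^\times$ for all $\ell\in\fn$. By \eqref{eq:skew}, $\widetilde M_{\ell^*\ell}\widetilde M_{\ell\ell^*}\neq0$.

Take indeterminates $t_\ell$ for $\ell\in\fn\cup\ell^*$, let $\mathbf t$ be the diagonal matrix they form, and put
\[
\kappa=\sum_{\fn'\subseteq\fn\cup\ell^*}\kappa_{\fn'}\prod_{\ell\in\fn'}t_\ell,\qquad\vartheta=\frac{\phi(\kappa)}{\phi(\kappa_\emptyset)},\qquad\Delta=\det(1-\mathbf t\widetilde M).
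\]
Over $\operatorname{Frac}A$ we have $\kappa=\vartheta\kappa_\emptyset+\sum\beta_\ell\tilde x_\ell$, where $\kappa(\sigma_\ell)=\beta_\ell v_\ell$. Proposition \ref{prop:kolyvagin} says that $\beta_\ell=t_\ell\alpha_\ell(\kappa)$. That is,
\[
(1-\mathbf t\widetilde M)(\beta_\ell)_\ell=\vartheta\cdot(t_\ell\,\alpha_\ell(\kappa_\emptyset))_\ell .
\]
By Cramer's rule, $\Delta\beta_\ell=\vartheta N_\ell$. The polynomials $N_\ell$ have degree at most one in each variable and no constant term, and they are not all zero.

We claim that $\Delta$ is irreducible and involves every variable. Each variable occurs in at most one irreducible factor. If $t_\ell$ and $t_{\ell^*}$ did not occur in a common factor, the coefficient of $t_\ell t_{\ell^*}$ would be the product of those of $t_\ell$ and $t_{\ell^*}$. This would mean $\widetilde M_{\ell^*\ell}\widetilde M_{\ell\ell^*}=0$, so the claim holds.

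It follows that $\Delta$ divides no non-zero $N_\ell$. Hence it divides $\vartheta$. Comparing degrees and constant terms gives $\vartheta=\Delta$, which proves \eqref{eq:minor}. \qed

\subsection{Proof of Theorem \ref{thm:minors}(2)}\label{sec:imc}
Let $A'$ be the localization of $\cO[[X,Y_q:q\in\fq]]$ at $(X,I)$. It is a regular local ring with residue field $L$. Over it, $\bC_\fq$ is quasi-isomorphic to a complex $A'^{\,d+1}\to A'^{\,d}$ in degrees $1$ and $2$, whose matrix $\Phi$ vanishes at the closed point. Let $w$ be the vector of signed maximal minors of $\Phi$.

Restrict $\Phi$ to the plane $X=0$, $Y\in\Pi$ of Proposition \ref{prop:heights}(2). Its linear part has rank $d$ at every non-zero point of $\Pi\otimes\overline L$. So the parts of degree $d$ of the restricted minors have no common factor. Hence the entries of $w$ are coprime in $A'$, and $\ker\Phi=A'w$. Write $z_\emptyset=aw$.

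Modulo $I$, the complex computes the Iwasawa cohomology localized at $(X)$, by \eqref{eq:gysin}. There $z_\emptyset$ becomes a unit multiple of Kato's zeta element, since the extra factors in (K1) and (K2) do not vanish at $\chi$. The length of $\rH^1/\langle w\rangle$ equals that of $\rH^2$. So the main conjecture at $\chi$ forces $a$ to be a unit. Then $z_\emptyset$ is non-zero in $\bH^1_\fq(A/X)$, and \eqref{eq:phi} gives $\delta_{\emptyset,\chi}\neq0$.

Finally, suppose that $L(E/F,1)\neq0$. Then each $\delta_{\emptyset,\chi}$ has non-zero constant term. The Bloch--Kato Selmer groups of the $V_\chi$ vanish \cite[Thm.~14.2]{Kato}, so Step 3 in the proof of Proposition \ref{prop:heights} gives $\bS(K)=0$ for every $\fq$. This is all that is used outside the present subsection. \qed

\section{The structure of Selmer groups: Proof of Theorem \ref{thm:structure}}\label{sec:structure}
\subsection{Base primes}
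Let $o$ be a Kolyvagin prime. Call another Kolyvagin prime $\ell$ \emph{transversal} if $\lambda_\ell(v_o)\in\Z_p^\times$. There is a basis $\lambda_1,\lambda_2$ of $\Hom(T,\Z_p)$ with both $\lambda_i(v_o)$ units, even for $p=2$. So Lemma \ref{lem:visible}, applied to $\bS(\Lambda^\vee)$, shows that
\begin{equation}\label{eq:span}
I\cX\subseteq\sum_{\ell\text{ transversal}}R\,\alpha_\ell .
\end{equation}
Let $\ell$ be transversal, $q\in\fq$ and $k\in\{0,1\}$. Let $\ell'$ represent $\sigma_q^k\sigma_o\sigma_q^{-k}\varphi_\ell$. Cocycles unramified at $o$ vanish on $\sigma_q^k\sigma_o\sigma_q^{-k}$, and $x_o$ takes the value $\gamma_q^{-k}v_o$ there. Hence
\begin{equation}\label{eq:shift}
\alpha_{\ell'}=\alpha_\ell\ \text{ in }\cX,\qquad M_{\ell'o}=M_{\ell o}+\lambda_\ell(v_o)\,\gamma_q^{-k}.
\end{equation}

\begin{lem}\label{lem:base}
A Kolyvagin prime $o$ is a base prime if and only if $M_{\ell o},M_{o\ell}\in R$ for all $\ell\neq o$. Base primes exist.
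\end{lem}
\begin{proof}
By Theorem \ref{thm:minors} and \eqref{eq:skew}, the element $D_{o\ell}-D_oD_\ell=-M_{\ell o}M_{o\ell}$ is a unit multiple of $M_{\ell o}M_{\ell o}^\iota$. This gives one implication.

Conversely, let $o$ be a base prime and $\ell$ transversal. By \eqref{eq:shift}, $\gamma_q^kM_{\ell o}+\gamma_q^{-k}M_{\ell o}^\iota\in R$ for $k=0,1$. So $(\gamma_q-\gamma_q^{-1})M_{\ell o}\in R$ for all $q\in\fq$. The elements $\gamma_q-\gamma_q^{-1}$ are coprime, whence $M_{\ell o}\in R$. By \eqref{eq:span} and Proposition \ref{prop:pairing}, $\langle\,\cdot\,,\alpha_o\rangle$ vanishes on $I\cX$, and therefore on $\cX$. So $M_{\ell o}\in R$ for all $\ell\ne o$, and $M_{o\ell}\in R$ by \eqref{eq:skew}.

For existence it suffices, by Proposition \ref{prop:pairing}, to find $o$ with $\alpha_o=0$ in $\cX$. Choose $g\in\cG_\lambda$ for some $\lambda$. Choose $h\in\cG_0$ with $\lambda\circ\rho(h)=t^{-1}\lambda$ for an integer $t>1$. Then $\rho(hgh^{-1})=\rho(g)^{t^2}$, whereas $\lambda(x(hgh^{-1}))=t^{-1}\lambda(x(g))$ for every cocycle $x$. Put $g'=(hgh^{-1})^tg^{-1}$. We have $\rho(g')=\rho(g)^{t^3-1}\ne1$, and $\lambda(x(g'))=0$ for every $x$. Let $o$ represent $g'$.
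\end{proof}

\subsection{Generators of the Selmer module}
Fix a base prime $o$. Give $\cX\oplus\cX^\iota$ the symmetric pairing
\[
[(a,b),(a',b')]=\langle a,b'\rangle+\langle a',b\rangle .
\]
By \eqref{eq:duals} and Proposition \ref{prop:pairing}, the induced map from $\cX\oplus\cX^\iota$ to its dual is isomorphic to the natural map
\begin{equation}\label{eq:natural}
\cX\oplus\cX^\iota\longrightarrow\cY\oplus\cY^\iota .
\end{equation}
For $\ell\in\cP$, Lemma \ref{lem:base} allows us to define
\[
m_\ell=\big(M_{o\ell}\cdot\alpha_\ell,\ M_{\ell o}\cdot\epsilon_\ell\alpha_\ell\big)\in\cX\oplus\cX^\iota .
\]
Let $\cM'$ be the $R$-span of the $m_\ell$. Expanding the minors in the definition of $C$ gives, for $\ell\neq\ell'$,
\begin{equation}\label{eq:cumulant}
C(\ell,\ell')=M_{o\ell}M_{\ell\ell'}M_{\ell'o}+M_{o\ell'}M_{\ell'\ell}M_{\ell o}=[m_\ell,m_{\ell'}].
\end{equation}

\begin{prop}\label{prop:generation}
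The support of $(\cX\oplus\cX^\iota)/\cM'$ has codimension at least three. This remains true if finitely many of the $m_\ell$ are omitted.
\end{prop}
\begin{proof}
Consider the additive map $s:\cX\to\cX\oplus\cX^\iota$ given by $s(a)=(-\epsilon_o^{-1}a,a)$. By \eqref{eq:skew}, $m_\ell=\epsilon_\ell\,s(M_{\ell o}^\iota\alpha_\ell)$. Let $\ell$ be transversal, and compare $m_\ell$ with $m_{\ell'}$ for the primes $\ell'$ of \eqref{eq:shift}. We find that $s(\alpha_\ell)$ and $s(\gamma_q\alpha_\ell)$ lie in $\cM'$. Hence so do
\begin{align*}
s(\gamma_q\alpha_\ell)-\gamma_q^{-1}s(\alpha_\ell)&=-\epsilon_o^{-1}(\gamma_q-\gamma_q^{-1})\cdot(\alpha_\ell,0),\\
s(\gamma_q\alpha_\ell)-\gamma_q\,s(\alpha_\ell)&=-(\gamma_q-\gamma_q^{-1})\cdot(0,\alpha_\ell).
\end{align*}
By \eqref{eq:span}, the quotient is killed by $Y_q(\gamma_q-\gamma_q^{-1})$ for every $q\in\fq$. These elements generate an ideal of height $\#\fq\geq3$. Each prime used here can be replaced by infinitely many others which represent the same element. This gives the last assertion.
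\end{proof}

\subsection{End of the proof}
\subsubsection{}
Send $m\in\cM'$ to the function $\ell\mapsto[m,m_\ell]$, taken modulo functions of finite support. By \eqref{eq:cumulant}, this maps $\cM'$ onto $\cM$. Suppose that $m$ lies in the kernel. By Proposition \ref{prop:generation}, $[m,\cdot\,]$ factors through a pseudo-null module, so it is zero. The map \eqref{eq:natural} is injective by Lemma \ref{lem:reflexive}, so $m=0$.

Thus $\cM\simeq\cM'$. In particular $\cM$ is finitely generated and torsion, and $[\ ,\ ]$ gives a symmetric pairing on it which extends $C$. This extension is unique, since by Proposition \ref{prop:generation} the functional $[m_\ell,\cdot\,]$ is determined by its values on the $m_{\ell'}$ with $\ell'\neq\ell$.

The groups $\Ext^1_\Lambda(-,\Lambda)$ and $\Ext^2_\Lambda(-,\Lambda)$ of $(\cX\oplus\cX^\iota)/\cM'$ vanish, again by Proposition \ref{prop:generation}. With Lemma \ref{lem:reflexive} this gives
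\[
\cM^*\simeq(\cX\oplus\cX^\iota)^*\simeq\cY\oplus\cY^\iota,\qquad\cM^{**}\simeq\cX\oplus\cX^\iota ,
\]
and identifies $\cM^{**}\to\cM^*$ with \eqref{eq:natural}. Formula \eqref{eq:main} now follows from Proposition \ref{prop:control}.

If $a_q\not\equiv2\pmod p$ for all $q\in\fq$, then each $\det(\varphi_q-1)$ is a unit. The local $\bH^0$ and $\bH^1$ at $\fq$ vanish, so $\cX=\cY$. This completes the proof of Theorem \ref{thm:structure}. \qed

\subsubsection{}
It remains to deduce (1) and (2) of Theorem \ref{thm:main}. The two summands in \eqref{eq:main} are always isomorphic as $\Z_p$-modules. They are equal as $\Z_p[G]$-modules if $G$ has exponent two. If $p\nmid\#G$, then $\Z_p[G]$ is a product of discrete valuation rings. The $\chi$- and $\bar\chi$-parts of the Selmer group have the same corank, by case (A) in \S\ref{sec:heights}. Their quotients by the maximal divisible subgroups are dual under the Cassels--Tate pairing. So the two summands are again isomorphic as $\Z_p[G]$-modules. In each case the Krull--Schmidt theorem recovers one summand from the sum. \qed

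\end{document}
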